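\documentclass{amsart}
\usepackage{amssymb, enumerate}

\numberwithin{equation}{section}

\newenvironment{enumeratea}{\begin{enumerate}[\upshape(a)]}{\end{enumerate}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\SB}{\operatorname{SB}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
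\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Birational automorphisms of Severi--Brauer varieties]{A fixed valuation
theorem\\ and birational automorphisms of Severi--Brauer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study normal subgroups of the group $\Bir(X)$ of birational automorphisms of
a Severi--Brauer variety $X$ of arbitrary dimension, in characteristic $0$. If
$X$ comes from a generic division algebra of degree $n$, we show that $\Bir(X)$
is residually nilpotent precisely when $n$ is a prime power. The main tool is a
Fixed Valuation Theorem: the function field of $X$ has a $p$-adic absolute value
for which all birational automorphisms are uniformly close to the identity. For
an arbitrary division algebra whose degree is not $3$, $6$ or a power of $2$, we
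show that $\Bir(X)$ maps onto $\ZZ$, so that it is neither simple nor perfect.
We also prove a fixed valuation theorem for generic hypersurfaces.
\end{abstract}


\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

Let $K$ be a field of characteristic $0$, let $A$ be a central simple
$K$-algebra of degree $n \ge 2$, and let $X = \SB(A)$ be its Severi--Brauer
variety. We write $\Bir(X)$ for the group of birational automorphisms of $X$
defined over $K$. If $A$ is a matrix algebra, then $X = \PP^{n-1}$ and $\Bir(X)$
is the Cremona group. In general $\Bir(X)$ may be thought of as a twisted form
of the Cremona group.

One of the first things to ask about such a group is whether it is simple. For
the Cremona group this question goes back to Enriques. It was answered in the
negative by S.~Cantat and S.~Lamy~\cite{cl} for the complex plane, and by
J.~Blanc, S.~Lamy and S.~Zimmermann~\cite{blz} in higher dimensions; see
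also~\cite{ls}. For non-split Severi--Brauer surfaces, J.~Blanc, J.~Schneider
and E.~Yasinsky~\cite{bsy} used the classification of Sarkisov links to show
that $\Bir(X)$ is neither simple nor perfect. No such classification is
available in higher dimensions, and as far as we know the question was open for
division algebras of prime degree $\ge 5$ and for generic division algebras of
prime power degree $\ge 5$.

In this paper we answer it in both cases. For generic algebras the answer is an
extreme one. Fix a base field $k$ of characteristic $0$. Let $G$ be $\PGL_n$ or
$\GL_n/\mu_d$, where $d$ is a divisor of $n$ with the same prime factors as $n$.
A generically free representation $V$ of $G$ gives rise to a $G$-torsor over
$K = k(V)^G$, and thus to a division algebra over $K$. We call it a
\emph{generic division algebra of degree $n$}. Amitsur's algebra of generic
matrices is the case where $G = \PGL_n$ acts on tuples of matrices. Recall that
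a group is \emph{residually nilpotent} if its lower central series has trivial
intersection.

\begin{theorem} \label{thm.main}
Let $A$ be a generic division algebra of degree $n$ and let $X = \SB(A)$.
\begin{enumeratea}
\item $\Bir(X)$ is residually nilpotent if and only if $n$ is a prime power.
\item If $n$ is a power of a prime $p$, then every finitely generated subgroup
of $\Bir(X)$ is residually a finite $p$-group, and every periodic subgroup is an
elementary abelian $p$-group.
\end{enumeratea}
\end{theorem}

Thus in prime power degree $\Bir(X)$ does not even contain a non-trivial perfect
subgroup. Some hypothesis on $A$ is needed here: C.~Shramov~\cite{shramov} found
non-split Severi--Brauer surfaces with a faithful action of the non-abelian
group of order $21$, which is not nilpotent.

Theorem~\ref{thm.main} rests on the following ``Fixed Valuation Theorem''. By a
\emph{$p$-adic absolute value} we mean a real-valued non-archimedean absolute
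value with $|p| < 1$. For a power $q > 1$ of $p$ we set
$\eps_q = |p|^{1/\varphi(q)} < 1$. This is the absolute value of $\zeta - 1$,
where $\zeta$ is a primitive $q$th root of unity. If $\zeta \in K$, we write
$(a, b)_q$ for the symbol algebra with generators $\alpha, \beta$ and relations
$\alpha^q = a$, $\beta^q = b$, $\beta\alpha = \zeta\alpha\beta$.

\begin{theorem} \label{thm.fixed}
Let $k$ be a field of characteristic $0$ containing a primitive $q$th root of
unity. Assume that one of the following holds.
\begin{enumeratea}
\item $A = (a, b)_q$ over a field $K \supseteq k$, and $K$ has a $p$-adic
absolute value for which $a$ and $b$ are units with $p$-independent residues.
\item $q = p$ and $A = (a_1, b_1)_p \otimes \dots \otimes (a_r, b_r)_p$ over the
field of rational functions $K = k(a_1, b_1, \dots, a_r, b_r, z_1, \dots, z_s)$.
\end{enumeratea}
Then the function field $L$ of $X = \SB(A)$ has a $p$-adic absolute value such
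that
\[ |f^* u - u| \le \eps_q \, |u| \qquad
\text{for all $f \in \Bir(X)$ and all $u \in L$.} \]
\end{theorem}

Part (a) applies, for example, to $(a, b)_q$ over $\mathbb{C}(a, b)$. It follows
that the centralizer of the Heisenberg subgroup $(\ZZ/q)^2 \subset \PGL_q$ in
the complex Cremona group is residually nilpotent; see
Corollary~\ref{cor.heisenberg}.

The reduction modulo $p$ which appears in the proof of part (a) is a quasilinear
hypersurface. That such hypersurfaces can have very few rational self-maps is
known from the work of B.~Totaro~\cite{totaro} and S.~Scully~\cite{scully}.
Reduction modulo $p$ was used by N.~Chen, L.~Ji and D.~Stapleton~\cite{cjs} to
control birational automorphisms of complex Fano hypersurfaces, by means of
J.~Koll\'ar's non-ruled degenerations~\cite{kollar95}. Our varieties are
geometrically rational, and the control comes from the Brauer class instead. The
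passage from a congruence to group theory is of a classical kind;
compare~\cite{bl, cx}.

For algebras which are not generic we have the following result.

\begin{theorem} \label{thm.all}
Let $A$ be a central simple algebra of degree $n$ over a field of
characteristic $0$. Assume that $n$ is not $3$, $6$ or a power of $2$. If
$n = 5$ or $10$, assume also that $5$ divides the index of $A$. Then there is a
surjective homomorphism $\Bir(\SB(A)) \to \ZZ$. In particular, $\Bir(\SB(A))$ is
not simple, not perfect, and not generated by elements of finite order.
\end{theorem}

Here the method is different. We evaluate the invariants of H.-Y.~Lin and
E.~Shinder~\cite{ls}, who treated projective spaces, on a closed chain of
birational maps of the kind that S.~L.~Tregub~\cite{tregub} used in his work on
Amitsur's conjecture. The table below records what is now known for a division
algebra of degree $n$. We do not settle the question in degree $6$, nor for
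arbitrary algebras of $2$-power degree.

\begin{center}
\vspace{0.2cm}
\begin{tabular}{|c|c|c|}
\hline
$n$ & $A$ generic & $A$ arbitrary \\
\hline
$2^r$ & residually nilpotent & --- \\
\hline
$3$ & residually nilpotent & not perfect \cite{bsy} \\
\hline
odd prime power $\ge 5$ & residually nilpotent & maps onto $\ZZ$ \\
\hline
$6$ & not residually nilpotent & --- \\
\hline
all other $n$ & not residually nilpotent & maps onto $\ZZ$ \\
\hline
\end{tabular}
\vspace{0.2cm}
\end{center}

Theorems~\ref{thm.fixed}, \ref{thm.main} and~\ref{thm.all} are proved in
Sections~\ref{sect.fixed}, \ref{sect.main} and~\ref{sect.all}, respectively. In
Section~\ref{sect.hyper} we show that the conclusion of the Fixed Valuation
Theorem also holds for the generic hypersurface of any degree $d \ge 2$, in
particular for the generic quadric.

\section{Preliminaries} \label{sect.prel}

\subsection{Absolute values}
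Every field of characteristic $0$ has a $p$-adic absolute value, obtained by
extending the one on $\mathbb{Q}$. Given such an absolute value on $F$, we
denote the valuation ring by $\cO_F$, its maximal ideal by $\fm$ and the residue
field by $\widetilde F$. The \emph{Gauss absolute value} on $F(x_1, \dots, x_m)$
assigns to a polynomial the largest absolute value of its coefficients.

Elements $a_1, \dots, a_r$ of a field $\kappa$ of characteristic $p$ are
\emph{$p$-independent} if $da_1 \wedge \dots \wedge da_r \ne 0$ in
$\Omega^r_{\kappa/\mathbb{F}_p}$. Equivalently,
$\kappa(a_1^{1/q}, \dots, a_r^{1/q})$ has degree $q^r$ over $\kappa$ for one,
and then for every, power $q > 1$ of $p$. This property is preserved by
separable extensions of $\kappa$.

\begin{lemma} \label{lem.models}
Let $B$ be an $\cO_F$-algebra and $\mathfrak p$ a prime ideal of $B$. Assume
that either
\begin{enumeratea}
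\item $B$ is a free $\cO_F$-module and $\mathfrak p = \fm B$, or
\item $B$ is a domain, smooth over $\cO_F$, and $\mathfrak p$ is minimal over
$\fm B$.
\end{enumeratea}
Then $B$ is a domain, and the absolute value extends to its fraction field $L$
in such a way that $\cO_L = B_{\mathfrak p}$ and $|L^*| = |F^*|$. In case {\rm
(b)} the extension $\widetilde L/\widetilde F$ is separable.
\end{lemma}

\begin{proof}
(a) Give $B \otimes F$ the maximum norm with respect to a basis of $B$. This
norm is multiplicative because $B/\fm B$ is a domain.

(b) Near $\mathfrak p$ the algebra $B$ is \'etale over a polynomial ring. Hence
$B_{\mathfrak p}$ is a local ring of an \'etale algebra over the valuation ring
of a Gauss absolute value, at a prime over the maximal ideal. Such a ring is the
valuation ring of an unramified extension.
\end{proof}

\subsection{Severi--Brauer varieties}
For a commutative $K$-algebra $S$, the $S$-points of $\SB(A)$ are the left
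ideals $I \subset A_S$ such that $A_S/I$ is locally free of rank $n$.
Equivalently, $\SB(A)$ is the twist of $\PP(V)$ by a $\PGL(V)$-torsor, where
$\dim V = n$. Twisting the Grassmannian $\Gr(m, V)$ instead, we obtain a
generalized Severi--Brauer variety. It has a $K$-point if and only if the index
of $A$ divides $m$, and then its $K$-points are dense. A Severi--Brauer variety
is determined by its dimension and its Brauer class, and
$\SB(\mathrm{M}_s(A))$ is birational to $\SB(A) \times \PP^{(s-1)n}$. For these
facts see~\cite{gs} and~\cite{blanchet}. We write $\sim$ for birational
equivalence over $K$.

The next lemma is due to Koll\'ar~\cite{kollar25}. We include the short proof.

\begin{lemma} \label{lem.product}
If $A_1$ and $A_2$ have coprime degrees $n_1, n_2 \ge 2$, then
\[ \SB(A_1 \otimes A_2) \sim
\SB(A_1) \times \SB(A_2) \times \PP^{(n_1 - 1)(n_2 - 1)} . \]
\end{lemma}

\begin{proof}
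Say $n_1 < n_2$, and let $\SB(A_i)$ be a twist of $\PP(V_i)$. Let $Y$ be the
corresponding twist of $\Gr(n_1, V_2)$. Over $K(Y)$ the index of $A_2$ divides
both $n_1$ and $n_2$, so $A_2$ splits. Sending a tensor to its image in $V_2$
defines an equivariant rational map
$\PP(V_1 \otimes V_2) \dashrightarrow \Gr(n_1, V_2)$, whose fiber over $U$ is
open in $\PP(V_1 \otimes U)$. Hence
\[ \SB(A_1 \otimes A_2) \sim Y \times \SB(\mathrm{M}_{n_1}(A_1))
\sim Y \times \SB(A_1) \times \PP^{n_1(n_1 - 1)} . \]
The twisted variety of flags of dimensions $(1, n_1)$ in $V_2$ is birational
both to $Y \times \PP^{n_1 - 1}$ and to $\SB(A_2) \times \Gr(n_1 - 1, n_2 - 1)$.
The lemma follows by substituting and counting dimensions.
\end{proof}

\subsection{Generic algebras}
The following standard lemma lets us pass from a generic algebra to any special
one.

\begin{lemma} \label{lem.generic}
Let $A$ be a generic division algebra of degree $n$ over $K = k(V)^G$, and let
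$B$ be a central simple algebra of degree $n$ over a field $K_1 \supseteq k$. If
$G = \GL_n/\mu_d$, assume that the exponent of $B$ divides $d$. Then $K$ embeds
in a field of rational functions $K' = K_1(z_1, \dots, z_s)$ in such a way that
$A \otimes_K K' \simeq B \otimes_{K_1} K'$.
\end{lemma}

\begin{proof}
The algebra $B$ comes from a $G$-torsor $T \to \Spec K_1$; see
\cite[Lemma 2.6]{ber}. By Hilbert's Theorem 90, $(T \times_k V)/G$ is an affine
space over $K_1$. Let $K'$ be its function field. Over $K'$ the $G$-torsor
$T \times_k V \to (T \times_k V)/G$ is pulled back both from $T$ and from the
generic fiber of $V \dashrightarrow V/G$.
\end{proof}

\section{Anchored varieties} \label{sect.anchored}

In this section $X$ is a geometrically integral variety over $K$, and $q > 1$ is
a power of a prime $p$. We identify $\Bir(X)$ with the group of
$K$-automorphisms of $L = K(X)$.

\begin{definition}
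We say that $X$ is \emph{$q$-anchored} if $L$ has a $p$-adic absolute value such
that $|f(u) - u| \le \eps_q |u|$ for all $f \in \Bir(X)$ and all $u \in L$.
\end{definition}

Since $\eps_q < 1$, every $f \in \Bir(X)$ then preserves this absolute value.

\begin{lemma} \label{lem.test} \hfil
\begin{enumeratea}
\item If $X_{K'}$ is $q$-anchored for some field extension $K'/K$, then so is
$X$.
\item Suppose we are given a $p$-adic absolute value on $L$, a subfield
$F \subseteq K$ with $|F^*| = |L^*|$, and elements $x_1, \dots, x_m \in L$ such
that $\cO_L$ is a localization of $\cO_F[x_1, \dots, x_m]$. If
$|f(x_i) - x_i| \le \eps_q$ for all $i$ and all $f \in \Bir(X)$, then $X$ is
$q$-anchored.
\end{enumeratea}
\end{lemma}

\begin{proof}
(a) Every $f \in \Bir(X)$ extends to a $K'$-automorphism of $K'(X)$. So we can
restrict the absolute value from $K'(X)$ to $L$.

(b) Let $J \subset \cO_L$ be the ideal of elements of absolute value at most
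$\eps_q$. Then $f(u) \in u + J$ for every $u \in \cO_F[x_1, \dots, x_m]$. Each
element of $\cO_L$ is a quotient of two such elements, with a denominator of
absolute value $1$. Hence $f(u) \in u + J$ for every $u \in \cO_L$. Finally, any
$u \in L^*$ can be scaled by an element of $F^*$ to have absolute value $1$.
\end{proof}

\begin{proposition} \label{prop.group}
Suppose that $X$ is $q$-anchored, and let $\Gamma = \Bir(X)$.
\begin{enumeratea}
\item $\Gamma$ is residually nilpotent, and its finitely generated subgroups are
residually finite $p$-groups.
\item The order of every torsion element of $\Gamma$ divides $q$.
\item If $q = p$, then every periodic subgroup of $\Gamma$ is an elementary
abelian $p$-group.
\end{enumeratea}
\end{proposition}

\begin{proof}
For a $K$-linear map $h \colon L \to L$ put $\|h\| = \sup_{u \ne 0} |h(u)|/|u|$.
This norm is ultrametric and submultiplicative. For $i \ge 1$ set
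\[ \Gamma_i = \{ f \in \Gamma \, : \, \|f - 1\| \le \eps_q^{\,i} \} . \]
Then $\Gamma_1 = \Gamma$ and $\bigcap_i \Gamma_i = \{ 1 \}$.

(a) The elements of $\Gamma$ are isometries. Thus the identities
\[ fg - 1 = (f - 1)g + (g - 1), \quad f^{-1} - 1 = -f^{-1}(f - 1), \quad
gfg^{-1} - 1 = g(f - 1)g^{-1} \]
show that $\Gamma_i$ is a normal subgroup. Since
$fg - gf = (f - 1)(g - 1) - (g - 1)(f - 1)$, we have
$[\Gamma_i, \Gamma_j] \subseteq \Gamma_{i+j}$. So each $\Gamma/\Gamma_i$ is
nilpotent. For $f \in \Gamma_i$ the binomial formula gives
\[ \|f^p - 1\| \le \max \bigl( |p| \, \eps_q^{\,i}, \, \eps_q^{\,pi} \bigr)
\le \eps_q^{\,i+1} , \]
so $\Gamma_i/\Gamma_{i+1}$ is an elementary abelian $p$-group. A finitely
generated subgroup of $\Gamma/\Gamma_i$ is therefore nilpotent of $p$-power
exponent, hence a finite $p$-group.

(b) Let $f$ have order $m > 1$, and let $\Phi_m$ be the $m$th cyclotomic
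polynomial. All roots of $\Phi_m(1 + T)$ have the same absolute value $\rho$.
Here $\rho = \eps_m$ if $m$ is a power of $p$, and $\rho = 1$ otherwise. The
coefficient of $T^j$ in $\Phi_m(1 + T)$ has absolute value at most
$\rho^{\varphi(m) - j}$, with equality for $j = 0$. If $\|f - 1\| < \rho$, the
constant term dominates and $\Phi_m(f)$ is injective on $L$. This contradicts
the normal basis theorem. Hence
\begin{equation} \label{e.torsion}
\rho \le \|f - 1\| \le \eps_q ,
\end{equation}
which forces $m$ to divide $q$.

(c) Since $\rho \ge \eps_p$ in all cases, \eqref{e.torsion} shows that
$\Gamma_2$ is torsion-free. So a periodic subgroup embeds in
$\Gamma_1/\Gamma_2$.
\end{proof}

\section{The fixed valuation theorem} \label{sect.fixed}

We have to show that the varieties in Theorem~\ref{thm.fixed} are $q$-anchored.
The first two steps apply to any algebra
\[ A = (a_1, b_1)_q \otimes \dots \otimes (a_r, b_r)_q \]
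of degree $n = q^r$. Let $\alpha_i, \beta_i$ be its standard generators, and let
$E = K[\alpha_1, \dots, \alpha_r]$. This is an \'etale subalgebra with basis
$\alpha^m = \alpha_1^{m_1} \cdots \alpha_r^{m_r}$, where $0 \le m_i < q$.
Conjugation by $\beta_i$ induces the automorphism
$\sigma_i \colon \alpha^m \mapsto \zeta^{m_i} \alpha^m$ of $E$. Put
$N_i(e) = e \, \sigma_i(e) \cdots \sigma_i^{q-1}(e)$.

\begin{lemma} \label{lem.chart}
The variety $X = \SB(A)$ has a dense open subvariety $X^\circ$ whose $S$-points
are the tuples $c = (c_1, \dots, c_r)$ of units of $E_S$ satisfying
\begin{equation} \label{e.cocycle}
c_i \, \sigma_i(c_j) = c_j \, \sigma_j(c_i) \quad \text{for all $i, j$}
\end{equation}
and $N_i(c_i) = b_i$ for all $i$. Suppose $L/K$ is a field extension such that
$E_L$ is a field. Then $X(L) = X^\circ(L)$, and for any $c, c' \in X(L)$ there
is a $g \in E_L^*$ such that $c_i' = c_i \, \sigma_i(g)/g$ for all $i$.
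\end{lemma}

\begin{proof}
Let $X^\circ$ be the locus of ideals $I$ for which $E_S \to A_S/I$ is bijective.
It is open. It is non-empty because, over an algebraic closure of $K$, the
simple $A$-module is free of rank $1$ over $E$. To give such an ideal is the
same as to give an $A_S$-module structure on $E_S$ extending multiplication; the
ideal is recovered as the annihilator of $1$. In such a structure $\beta_i$ must
act by $e \mapsto c_i \sigma_i(e)$ for some $c_i$. The stated equations say that
these operators commute and that their $q$th powers are the $b_i$.

If $E_L$ is a field and $I \in X(L)$, then $E_L \to A_L/I$ is a non-zero
$E_L$-linear map between spaces of the same dimension, hence a bijection. The
$A_L$-modules attached to $c'$ and $c$ have the same dimension, so they are
isomorphic. An isomorphism is $E_L$-linear, and thus is multiplication by some
$g \in E_L^*$. It commutes with $\beta_i$ exactly when
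$g c_i' = c_i \sigma_i(g)$.
\end{proof}

By the \emph{coordinates} of $c$ we will mean the coefficients of the $c_i$ in
the basis $\alpha^m$. The next lemma is the heart of the argument.

\begin{lemma} \label{lem.ball}
Let $L/K$ be a field extension with a $p$-adic absolute value for which
$a_1, \dots, a_r$ are units with $p$-independent residues in $\widetilde L$.
Then $E_L$ is a field. If $c \in X(L)$ has coordinates in $\cO_L$, then the
coordinates of every $c' \in X(L)$ differ from those of $c$ by at most $\eps_q$.
\end{lemma}

\begin{proof}
By assumption $\cO_L[\alpha_1, \dots, \alpha_r] \otimes \widetilde L$ is a
field. Hence the norm $|\sum g_m \alpha^m| = \max |g_m|$ on $E_L$ is
multiplicative, and $E_L$ is a field. Since
\[ \sigma_i(g) - g = \sum_m (\zeta^{m_i} - 1) \, g_m \alpha^m , \]
we have $|\sigma_i(g)/g - 1| \le \eps_q$ for \emph{every} $g \in E_L^*$.
Lemma~\ref{lem.chart} now gives $|c_i' - c_i| \le \eps_q |c_i| \le \eps_q$.
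\end{proof}

From now on $L = K(X)$, and $c \in X^\circ(L)$ is the generic point. If we apply
$f \in \Bir(X)$ to the coordinates of $c$, we obtain another $L$-point of $X$.
In view of Lemmas~\ref{lem.test}(b) and~\ref{lem.ball}, it suffices to find a
$p$-adic absolute value on $L$ and a subfield $F \subseteq K$ such that
\begin{enumerate}[\upshape(i)]
\item $|L^*| = |F^*|$, and $\cO_L$ is a localization of the $\cO_F$-algebra
generated by the coordinates of $c$;
\item $a_1, \dots, a_r$ are units with $p$-independent residues in
$\widetilde L$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm.fixed}(a)]
Here $r = 1$, and we take $F = K$. The variety $X^\circ$ is the generic fiber of
$\Spec B$, where
\[ B = \cO_K[x_0, \dots, x_{q-1}] \big/
\bigl( N_1(x_0 + x_1 \alpha + \dots + x_{q-1} \alpha^{q-1}) - b \bigr) . \]
The equation is monic in $x_0$, so $B$ is a free $\cO_K$-module. Since
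$\zeta \equiv 1 \pmod \fm$, the norm $N_1$ reduces to the $q$th power map. Thus
the equation reduces to
\[ x_0^q = h, \qquad \text{where }
h = \tilde b - \tilde a x_1^q - \dots - \tilde a^{q-1} x_{q-1}^q . \]
Over $\kappa = \widetilde K(x_1, \dots, x_{q-1})$ we have
$d\tilde a \wedge dh = d\tilde a \wedge d\tilde b \ne 0$. Hence
$\kappa(h^{1/q}, \tilde a^{1/q})$ has degree $q^2$ over $\kappa$. It follows
that $B/\fm B$ is a domain with fraction field $\kappa(h^{1/q})$, and that
$\tilde a$ is not a $p$th power in this field. Lemma~\ref{lem.models}(a) now
provides an absolute value satisfying (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.fixed}(b)]
Choose a $p$-adic absolute value on $k$, and give
$F = k(a_1, \dots, a_r, z_1, \dots, z_s)$ the Gauss absolute value. The
equations~\eqref{e.cocycle} vanish identically modulo $\fm$, so we divide them
by $\zeta - 1$. The operator $D_i = (\sigma_i - 1)/(\zeta - 1)$ preserves
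$R = \cO_F[\alpha_1, \dots, \alpha_r]$, and
\[ D_i(\alpha^m) = (1 + \zeta + \dots + \zeta^{m_i - 1}) \, \alpha^m
\equiv m_i \, \alpha^m \pmod{\fm R} . \]
Let $\cZ$ be the $\cO_F$-scheme whose $S$-points are the tuples
$(c_1, \dots, c_r)$ of units of $R \otimes S$ such that
\[ c_i \, D_i(c_j) = c_j \, D_j(c_i) \quad \text{for all $i, j$.} \]
It is a closed subscheme of an open subscheme of $\mathbb{A}^{rn}_{\cO_F}$, and
it has the section $e = (1, \dots, 1)$. Its generic fiber $\cZ_F$ is cut out
by~\eqref{e.cocycle}.

\smallskip
\emph{Step 1: $\cZ_F$ is a torus of dimension $N = n - 1 + r$.} Over an
algebraic closure of $F$, the algebra $R$ becomes the algebra of functions on
$(\ZZ/p)^r$, and the $\sigma_i$ become the shifts. Regard $(\ZZ/p)^r$ as the
vertex set of the standard cubical subdivision of $\mathbb{R}^r/p\ZZ^r$, and
$c_i$ as a function on the edges in the $i$th direction. Then~\eqref{e.cocycle}
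says that $c$ is a cellular $1$-cocycle with values in $\gm$. So $\cZ_F$ becomes
the diagonalizable group with character group $C_1/\partial C_2$, where
$C_\bullet$ is the cellular chain complex. This group is an extension of
$\partial C_1 \simeq \ZZ^{n-1}$ by $H_1 \simeq \ZZ^r$, hence is free of rank
$N$.

\smallskip
\emph{Step 2: $F(\cZ_F) = L$.} Applying $N_i$ to the equation
$\sigma_j(c_i)/c_i = \sigma_i(c_j)/c_j$, we see that $N_i(c_i)$ is fixed by all
the $\sigma_j$. Thus $c \mapsto (N_1(c_1), \dots, N_r(c_r))$ is a morphism
$\cZ_F \to \gm^r$. Its fiber over the generic point
$\Spec F(b_1, \dots, b_r) = \Spec K$ is the non-empty variety $X^\circ$.

\smallskip
\emph{Step 3: $\cZ$ is smooth over $\cO_F$ at the closed point $\tilde e$ of the
section $e$.} The tangent space to the special fiber at $\tilde e$ consists of
the tuples $u_i = \sum_m u_{i,m} \alpha^m$ with
\[ m_i \, u_{j,m} = m_j \, u_{i,m} \quad \text{for all $i$, $j$ and $m$.} \]
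The index $m = 0$ contributes $r$ to its dimension. Since $q = p$, each of the
other $n - 1$ indices is non-zero modulo $p$ and contributes $1$. So the tangent
space has dimension $N$.

Choose $rn - N$ of the equations of $\cZ$ whose differentials at $\tilde e$ are
independent. Near $\tilde e$ they define a scheme $\cW \supseteq \cZ$, smooth of
relative dimension $N$ over $\cO_F$. Such a scheme is normal, so after shrinking
we may assume that $\cW$ is integral. The closed subscheme $\cZ_F \cap \cW_F$ of
$\cW_F$ contains $e$, and so has dimension $N$ by Step 1. Hence it equals
$\cW_F$. Thus the remaining equations vanish on $\cW$, and $\cZ = \cW$ near
$\tilde e$.

\smallskip
Now apply Lemma~\ref{lem.models}(b) to a smooth affine neighborhood of
$\tilde e$ in $\cZ$. By Step 2 we obtain an absolute value on $L$
satisfying~(i). The residues of the $a_i$ are $p$-independent in $\widetilde F$,
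and $\widetilde L/\widetilde F$ is separable. So (ii) holds as well.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}} \label{sect.main}

Suppose first that $n = p^r$. Apply Lemma~\ref{lem.generic} to
\[ B = (a_1, b_1)_p \otimes \dots \otimes (a_r, b_r)_p \quad \text{over} \quad
K_1 = k(\zeta)(a_1, b_1, \dots, a_r, b_r) , \]
where $\zeta$ is a primitive $p$th root of unity. This algebra has degree $n$
and exponent $p$. We obtain an extension $K'/K$ over which $A$ is as in
Theorem~\ref{thm.fixed}(b). Hence $X_{K'}$ is $p$-anchored, and by
Lemma~\ref{lem.test}(a) so is $X$. Proposition~\ref{prop.group} now yields
part~(b) and the ``if'' direction of part~(a).

If $n$ is not a prime power, then $A = A_1 \otimes A_2$, where $A_1$ and $A_2$
have coprime degrees $\ge 2$. By Lemma~\ref{lem.product}, $X$ is birational to a
product with $\PP^1$. Hence $\Bir(X)$ contains the non-trivial perfect group
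$\mathrm{PSL}_2(K)$, and is not residually nilpotent. \qed

\medskip
We record two consequences of Theorem~\ref{thm.fixed}(a). In both of them $k$ is
a field of characteristic $0$ containing a primitive $q$th root of unity.

\begin{corollary} \label{cor.local}
Let $S$ be a smooth integral $k$-variety of dimension $m \ge 2$, and let
$z_1, \dots, z_m$ be a regular system of parameters at a $k$-point of $S$.
Suppose $A$ is a central simple algebra over a subfield of $k(S)$ which becomes
isomorphic to $(z_1, z_2)_q$ over $k(S)$. Then $\SB(A)$ is $q$-anchored.
\end{corollary}

\begin{proof}
Near the given point $S$ is \'etale over $\mathbb{A}^m$. Hence $k(S) = k(z)(y)$,
where $y$ is a root of an irreducible polynomial
\[ P(z, y) = y + (\text{terms of total degree} \ge 2) . \]
Choose a $p$-adic absolute value on $k$ and $\lambda \in k^*$. Put
$w_i = z_i/\lambda^q$, and let $K'$ be the completion of $k(w) = k(z)$ for the
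Gauss absolute value in the variables $w_i$. If $|\lambda|$ is small enough,
then $\lambda^{-q} P(\lambda^q w, \lambda^q y)$ has integral coefficients and
reduces to $y$. By Hensel's lemma $P$ has a root in $K'$, so $k(S)$ embeds in
$K'$ over $k(z)$. Over $K'$ we have $A \simeq (w_1, w_2)_q$. Now apply
Theorem~\ref{thm.fixed}(a) and Lemma~\ref{lem.test}(a).
\end{proof}

Thus, for an algebra over a function field, it is enough to have the form
$(z_1, z_2)_q$ on an \'etale neighborhood of a single point of some model.

\begin{corollary} \label{cor.heisenberg}
Let $H \simeq (\ZZ/q)^2$ be the subgroup of $\PGL_q(k)$ generated by
$U = \operatorname{diag}(1, \zeta, \dots, \zeta^{q-1})$ and the cyclic shift
$U'$ with $U'U = \zeta UU'$. Then the centralizer of $H$ in $\Bir(\PP^{q-1}_k)$
is residually nilpotent, and the orders of its torsion elements divide $q$.
\end{corollary}

\begin{proof}
Let $H$ act on $k(s, t)$ by scaling $s$ and $t$, and on matrices by conjugation,
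so that $sU$ and $tU'$ are invariant. Then $k(s, t)$ is an $H$-torsor over
$K = k(a, b)$, where $a = s^q$ and $b = t^q$. The twist of $\PP^{q-1}$ by this
torsor is $X = \SB((a, b)_q)$. Birational automorphisms commuting with $H$
descend to $X$, so the centralizer embeds in $\Bir(X)$. Apply
Theorem~\ref{thm.fixed}(a), with a Gauss absolute value on $K$, and
Proposition~\ref{prop.group}.
\end{proof}

\section{Arbitrary algebras} \label{sect.all}

This section contains the proof of Theorem~\ref{thm.all}. It is independent of
Sections~\ref{sect.anchored}--\ref{sect.main}.

\subsection{Counting exceptional divisors}
We recall the construction of Lin and Shinder~\cite{ls}. For a normal projective
$K$-variety $Y$, let $\cD(Y)$ be the set of valuations of $K(Y)$ given by the
prime divisors of $Y$. Let $w$ be an integer-valued function on birational
classes of $K$-varieties; we evaluate it on $v \in \cD(Y)$ through the residue
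field of $v$. A birational map $f \colon Y \dashrightarrow Y'$ identifies the
function fields, and then $\cD(Y)$ and $\cD(Y')$ differ by finite sets. Put
\[ c_w(f) = \sum_{v \in \cD(Y') \smallsetminus \cD(Y)} w(v) \; -
\sum_{v \in \cD(Y) \smallsetminus \cD(Y')} w(v) . \]
Clearly $c_w(g \circ f) = c_w(g) + c_w(f)$. In particular, $c_w$ is a
homomorphism $\Bir(Y) \to \ZZ$.

\subsection{Pfaffian transformations}
In this subsection the base field is algebraically closed of characteristic $0$.
Let $V$ be a vector space of odd dimension $m \ge 5$, and let
$W \subset \Lambda^2 V^*$ be a general subspace of dimension $m$. Set
\begin{align*}
G_W &= \{ \Lambda \in \Gr(2, V) \, : \,
\omega|_\Lambda = 0 \text{ for all } \omega \in W \} , \\
P_W &= \{ \omega \in \PP(W) \, : \, \dim \ker \omega \ge 3 \} , \\
T_W &= \{ (v, \omega) \in \PP(V) \times \PP(W) \, : \, v \in \ker \omega \} .
\end{align*}

The variety $G_W$ is a general linear section of $\Gr(2, V)$ of codimension $m$.
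Hence it is smooth and irreducible of dimension $m - 4$, has trivial canonical
bundle, and spans the projective space $\PP(W^\perp)$ of dimension
$\binom m2 - m - 1$. In particular, it is not uniruled. If $m \ge 7$, then
$\Pic(G_W)$ is generated by the hyperplane class, by the Lefschetz theorem.

The forms of odd corank $j$ have codimension $\binom j2$ in $\PP(W)$. So $P_W$
has dimension $m - 4$ and is smooth in codimension $1$. By~\cite{be} its
structure sheaf has a resolution
\[ 0 \to \cO(-m) \to \cO\bigl(-\tfrac{m+1}{2}\bigr)^{m} \to
\cO\bigl(-\tfrac{m-1}{2}\bigr)^{m} \to \cO \to \cO_{P_W} \to 0 \]
on $\PP(W)$. It follows that $P_W$ is normal and irreducible, that its canonical
class is trivial, and that $h^0(P_W, \cO(1)) = m$.

\begin{lemma} \label{lem.link}
The variety $T_W$ is smooth and irreducible. Its projections to $\PP(V)$ and
$\PP(W)$ are birational, and each has exactly one exceptional divisor, denoted
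by $E_W$ and $E'_W$ respectively. There are canonical dominant rational maps
$E_W \dashrightarrow G_W$ and $E'_W \dashrightarrow P_W$ whose general fibers
are rational surfaces.
\end{lemma}

\begin{proof}
The pairs $(v, \omega) \in \PP(V) \times \PP(\Lambda^2 V^*)$ with
$v \in \ker \omega$ form a projective bundle over $\PP(V)$, of total dimension
$\binom m2 - 1$. By Bertini's theorem $T_W$ is smooth of dimension $m - 1$. The
fibers of $T_W \to \PP(W)$ are non-empty projective spaces, so $T_W$ is
connected. The fiber over $v \in \PP(V)$ is the projectivized kernel of
\[ \theta_v \colon W \to (V/v)^*, \qquad \omega \mapsto \omega(v, \cdot) , \]
and is again a non-empty projective space. Hence both projections are
birational.

The preimage of the locus of corank $j$ has codimension $\binom j2 - (j - 1)$ in
$T_W$. This equals $1$ only for $j = 3$. So $T_W \to \PP(W)$ has a single
exceptional divisor $E_W'$, which is generically a $\PP^2$-bundle over $P_W$.
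Consequently $T_W$ has Picard number $2$, and the exceptional locus of
$T_W \to \PP(V)$ is a single prime divisor $E_W$.

The image $\Sigma$ of $E_W$ is the set of $v$ for which $\theta_v$ is not
surjective. It is also the image of the $\PP^1$-bundle
$J = \{ (v, \Lambda) : v \in \Lambda \}$ over $G_W$. Indeed, the fiber of $J$
over $v$ is the projective space of the dual of
$\operatorname{coker} \theta_v$. These fibers embed in $G_W$, which is not
uniruled, so the general fiber of $J \to \Sigma$ is a point. Thus $J \to \Sigma$
is birational, and $E_W \to \Sigma$ is generically a $\PP^1$-bundle. The
required map is $E_W \to \Sigma \dashrightarrow J \to G_W$.
\end{proof}

Part (a) of the next lemma is due to L.~Borisov and A.~C\u ald\u araru~\cite{bc}
for $m = 7$, and part (b) to E.~Shinder and Z.~Zhang~\cite{sz}. We give proofs,
since we need (a) for all $m$ and (b) in a form that can be twisted.

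\begin{lemma} \label{lem.centers} \hfil
\begin{enumeratea}
\item If $m \ge 7$, then $G_W$ is not birational to $P_{W'}$ for any general
$W$ and $W'$, equal or not.
\item If $m = 5$, there is a canonical isomorphism $\Pic^2(G_W) \simeq P_W$. The
$j$-invariant of these curves is a non-constant function of $W$.
\end{enumeratea}
\end{lemma}

\begin{proof}
(a) Suppose that $G = G_W$ and $P = P_{W'}$ have the same function field. Let
$\eta$ be a nowhere vanishing form of top degree on $G$. Since $G$ is smooth,
$\eta$ vanishes along every divisorial valuation outside $\cD(G)$. The divisor
of $\eta$ on $P$ is thus effective. It is linearly equivalent to $0$, so it is
$0$. Hence $\cD(P) \subseteq \cD(G)$, and $\Cl(P)$ is the quotient of
$\Cl(G) \simeq \ZZ$ by the classes of the divisors in
$\cD(G) \smallsetminus \cD(P)$. As $\Cl(P)$ is infinite, we conclude that
$\cD(P) = \cD(G)$. A hyperplane section of $P$ then corresponds to a divisor in
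$|\cO_G(l)|$ for some $l \ge 1$, and
\[ m = h^0(P, \cO(1)) = h^0(G, \cO(l)) \ge \tbinom m2 - m . \]
This is false for $m \ge 7$.

(b) Let $\cQ$ be the dual of the tautological bundle, restricted to the genus
$1$ curve $C = G_W$. It has rank $2$ and degree $5$. Since $C$ spans
$\PP(W^\perp) = \PP^4$, the kernel of $\Lambda^2 V^* \to H^0(\det \cQ)$ is $W$.
So $P_W$ consists of the forms $\ell \wedge \ell'$ such that $\ell$ and $\ell'$
are everywhere proportional as sections of $\cQ$.

The map $V^* \to H^0(\cQ)$ is injective, because a non-zero $\ell$ in its kernel
would give $\PP(\ell \wedge V^*) \subseteq P_W$. Moreover $H^0(\cQ^*) = 0$, for
otherwise all the planes $\Lambda \in C$ would contain a vector $v$, and $C$
would lie in $\PP(v \wedge V) = \PP^3$. By Riemann--Roch, $V^* = H^0(\cQ)$. A
line subbundle of $\cQ$ of degree $\ge 3$ would now give a plane in $P_W$. Hence
$\cQ$ is stable.

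It follows that $\dim \Hom(M, \cQ) = 1$ for every line bundle $M$ of degree $2$,
and that the non-zero maps embed $M$ as a subbundle. Thus
$M \mapsto \Lambda^2 H^0(M)$ defines a morphism $\Pic^2(C) \to P_W$. It is
injective, since $M$ is recovered as the subbundle spanned by $H^0(M)$. An
injective morphism of smooth projective curves in characteristic $0$ is an
isomorphism. Finally, by~\cite{be} every elliptic normal quintic is cut out by
the Pfaffians of a skew-symmetric $5 \times 5$ matrix of linear forms. So the
$j$-invariant of $P_W$ is not constant.
\end{proof}

\subsection{Closed chains}
We return to an arbitrary field $K$ of characteristic $0$.

\begin{proposition} \label{prop.chain}
Let $A$ be a central simple $K$-algebra of odd degree $m \ge 5$, non-split if
$m = 5$. Let $B$ be a smooth projective geometrically rational $K$-variety. Then
$\Bir(\SB(A) \times B)$ maps onto $\ZZ$.
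\end{proposition}

\begin{proof}
Let $X_1 = \SB(A)$ be the twist of $\PP(V)$ by a $\PGL(V)$-torsor, and let
$\xi$ be its Brauer class. The twist of $\PP(\Lambda^2 V^*)$ has class $-2\xi$,
whose index divides $m$. Hence $K$-points are dense in the twist of
$\Gr(m, \Lambda^2 V^*)$. Choose a general one. It is a subspace $W$ which is
stable under the twisted Galois action. So $\PP(W)$ descends to a Severi--Brauer
variety $X_2$ of dimension $m - 1$ and class $-2\xi$. The objects of
Lemma~\ref{lem.link} descend as well. We obtain a birational map
$f_1 \colon X_1 \dashrightarrow X_2$, and rational maps
$E_1 \dashrightarrow G_1$ and $E_1' \dashrightarrow P_1$ from the two
exceptional divisors of its resolution.

Repeat this construction with $X_2$, and so on. Since $m$ is odd,
$(-2)^t \xi = \xi$ for some $t \ge 1$, and then $X_{t+1} \simeq X_1$. This gives
\[ f = (f_t \circ \dots \circ f_1) \times \mathrm{id}_B \in \Bir(X_1 \times B) . \]

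We claim that, for general choices, no $P_i$ is birational to $G_1$ over $K$.
For $m \ge 7$ this is Lemma~\ref{lem.centers}(a). For $m = 5$,
Lemma~\ref{lem.centers}(b) allows us to assume that $j(G_1) \ne 0, 1728$ and
that $j(P_i) \ne j(G_1)$ for $i \ge 2$. It remains to consider
$P_1 \simeq \Pic^2(G_1)$. Let $\gamma$ be the class of $G_1$ in the
Weil--Ch\^atelet group of its Jacobian, so that $P_1$ has class $2\gamma$. The
hyperplane class is Galois invariant, so $5\gamma = 0$. On the other hand
$\gamma \ne 0$, because $G_1$ lies in the twist of $\Gr(2, V)$, which has no
$K$-points. The Jacobian has no automorphisms other than $\pm 1$. So an
isomorphism $P_1 \simeq G_1$ would give $2\gamma = \pm\gamma$, which is
impossible. This proves the claim.

Set $w(D) = 1$ if there is a dominant rational map $D \dashrightarrow G_1$ over
$K$ with geometrically irreducible generic fiber, and $w(D) = 0$ otherwise. Then
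\[ c_w(f) = \sum_{i=1}^t \bigl( w(E_i \times B) - w(E_i' \times B) \bigr) , \]
and $w(E_1 \times B) = 1$. Suppose that $w(E_i' \times B) = 1$ for some $i$. The
general fibers of $E_i' \times B \dashrightarrow P_i$ are geometrically
rational, and $G_1$ is not uniruled. Hence the map to $G_1$ factors through a
dominant map $P_i \dashrightarrow G_1$ with geometrically irreducible generic
fiber. As $\dim P_i = \dim G_1$, this map is birational, contrary to the claim.
Therefore $c_w(f) \ge 1$, and the image of $c_w$ is infinite cyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.all}]
Write $n = 2^a m$ with $m \ge 3$ odd, and $A = A' \otimes A''$ with
$\deg A' = m$ and $\deg A'' = 2^a$. By Lemma~\ref{lem.product} (or trivially, if
$a = 0$),
\[ \SB(A) \sim \SB(A') \times \SB(A'') \times \PP^{(m-1)(2^a - 1)} . \]
If $m \ge 7$, or if $n = 5$ or $10$, apply Proposition~\ref{prop.chain} to $A'$.
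In the remaining cases $a \ge 2$, so the last factor has dimension at least $6$.
Then $\SB(A) \sim \PP^6 \times B$ for some smooth projective geometrically
rational $B$, and we apply Proposition~\ref{prop.chain} to the matrix algebra of
degree $7$.
\end{proof}

\section{Birational automorphisms of generic hypersurfaces} \label{sect.hyper}

We conclude with a second family of anchored varieties. Let $k$ be a field of
characteristic $0$ and let $N, d \ge 2$. The \emph{generic hypersurface} of
degree $d$ in $\PP^N$ is given in affine coordinates $x_1, \dots, x_N$ by
\[ \sum_{|I| \le d} a_I \, x^I = 0 . \]
Here $I$ runs over multi-indices, the $a_I$ are independent variables, and the
hypersurface is regarded as a variety over the field $K$ that they generate over
$k$.

\begin{theorem} \label{thm.hyper}
The generic hypersurface $X$ of degree $d$ in $\PP^N$ is $p$-anchored for every
prime $p$ dividing $d$. In particular, $\Bir(X)$ is residually nilpotent, and it
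is torsion-free if $d$ is not a prime power.
\end{theorem}

\begin{proof}
Write $d = pm$. Put $t_J = a_{pJ}$ for $0 < |J| \le m$, and $s_I = a_I/p$ for
the multi-indices $I$ not divisible by $p$. Solving the equation for the
constant term $a_0$, we see that $L = K(X)$ is the field of rational functions
$k(t, s, x)$. Choose a $p$-adic absolute value on $k$, and give $L$ the Gauss
absolute value in these variables.

Let $f \in \Bir(X)$ and $y_i = f(x_i)$. For $0 < |J| \le m$ set
$\delta_J = y^J - x^J$, and let $\rho = \max |\delta_J|$. Both $x$ and $y$
satisfy the equation of $X$. Subtracting, we get
\[ \sum_J t_J \, \delta_J^{\,p} =
- \sum_J t_J \sum_{j=1}^{p-1} \binom pj x^{(p-j)J} \delta_J^{\,j}
\; - \; p \sum_I s_I \, (y^I - x^I) . \]
The residues of the $t_J$ are linearly independent over $\widetilde L^{\,p}$, so
the left hand side has absolute value $\rho^p$. Every monomial of degree at most
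$d$ is a product of at most $p$ monomials of degree at most $m$. Hence the right
hand side has absolute value at most $|p| \max(\rho, \rho^p)$. It follows that
$\rho \le |p|^{1/(p-1)} = \eps_p$. In particular $|f(x_i) - x_i| \le \eps_p$ for
all $i$, and Lemma~\ref{lem.test}(b) applies with $F = k(t, s)$. The last
assertions follow from Proposition~\ref{prop.group}.
\end{proof}

\begin{remark}
The results of~\cite{cjs} on torsion in $\Bir(X)$ hold over $\mathbb{C}$, for
$d$ large compared to $N$. Theorem~\ref{thm.hyper} has no restriction on $d$ and
$N$, but concerns only the maps defined over $K$. There can be many of these.
For $d = 2$ the group $\Bir(X)$ contains the projective orthogonal group, and
also the birational automorphisms of the generic fiber of every linear
projection.
\end{remark}

\end{document}
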